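\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\OS}{\Omega_{\mathrm S}}
\newcommand{\OF}{\Omega_{\mathrm F}}
\newcommand{\ES}{\mathcal E_{\mathrm S}}
\newcommand{\EF}{\mathcal E_{\mathrm F}}
\newcommand{\cL}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{^{\top}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avo}[1]{\langle #1\rangle_{\mathrm{op}}}
\newcommand{\avb}[1]{\langle #1\rangle_{\mathrm{bl}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}

\title{Quasilinear mixing of the flip Markov chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The flip chain of Mahlmann and Schindelhauer rewires a connected $\Delta$-regular graph on $n$ vertices by exchanging the end vertices of a random path of length three. Cooper, Dyer, Greenhill and Handley bounded its mixing time by $O(\Delta^{36}n^{16}\log n)$ for even $\Delta$, and conjectured that $O(n\log n)$ steps suffice when $\Delta$ is fixed. We prove this conjecture up to one logarithmic factor for every sufficiently large fixed degree. More precisely, there is an absolute constant $\Delta_0$ such that, if $\Delta\ge\Delta_0$ and $n\ge\Delta_0\Delta^3$, the mixing time is $O(\Delta n\log^2n)$ and $\Omega(\Delta n\log n)$, and the relaxation time is $\Theta(\Delta n)$. The main step shows that random flips turn any connected $\Delta$-regular graph into an expander in $O(\Delta n\log^2 n)$ steps, for all $\Delta\ge\Delta_0$. Earlier bounds of this kind needed the degree to grow with $n$.

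\bigskip
\noindent\emph{Keywords:} Markov chain; mixing time; regular graph; expander; flip
\end{abstract}

\section{Introduction}

A \emph{switch} replaces two disjoint edges $ab,cd$ of a graph by two non-edges $ac,bd$. It is a \emph{flip} if $bc$ is an edge. A flip preserves degrees and connectivity, and the adjacent vertices $b$ and $c$ can perform it with no knowledge of the rest of the graph. For these reasons Mahlmann and Schindelhauer~\cite{MS} proposed random flips as a way to keep a peer-to-peer network well connected. They showed that the resulting Markov chain converges to the uniform distribution on connected $\Delta$-regular graphs with vertex set $[n]$.

The protocol is useful only if each peer needs to perform few flips, however bad the initial network is. Supported by simulations, Cooper, Dyer, Greenhill and Handley~\cite{CDGH} conjectured that the mixing time is $O(n\log n)$ for fixed $\Delta$, and suggested $O(\Delta n\log n)$ in general. Our main result comes within a factor $\log n$ of this. We write $\tau(\varepsilon)$ for the number of steps needed to come within total variation distance $\varepsilon$ of uniform, from the worst connected starting graph.

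\begin{thm}\label{thm:main}
There are absolute constants $\Delta_0$ and $C$ with the following property. Let $\Delta\ge\Delta_0$ and $n\ge\Delta_0\Delta^3$, with $\Delta n$ even. Then the flip chain on connected $\Delta$-regular graphs with $n$ vertices satisfies
\[
C^{-1}\Delta n\log n\ \le\ \tau(\varepsilon)\ \le\ C\,\Delta n\,\log^2 n\,\log(\varepsilon^{-1})\qquad(0<\varepsilon\le1/4),
\]
and its relaxation time lies between $C^{-1}\Delta n$ and $C\Delta n$.
\end{thm}

The spectral gap alone cannot give such a result. The logarithm of the number of states has order $\Delta n\log n$, so even the optimal gap leads to a bound which is more than quadratic in $n$. We have to show directly that the chain escapes quickly from poorly connected graphs. Let $\mu(G)$ denote the second largest adjacency eigenvalue of $G$.

\begin{thm}\label{thm:expander}
For every $\eta>0$ there is a constant $C_\eta$ such that the following holds whenever $n>\Delta\ge C_\eta$. From any connected $\Delta$-regular graph on $n$ vertices, with probability at least $1-1/n$ the flip chain reaches a graph $G$ with $\mu(G)\le\eta\Delta$ within $C_\eta\,\Delta n\log^2n$ steps.
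\end{thm}

When $\Delta$ is constant, random fluctuations can create small eigenvalues of the Laplacian, and a union bound over the graph cannot exclude them. The idea of the proof is that such fluctuations need short cycles, while short cycles can persist only if there are small eigenvalues. We construct one potential function for each of these two defects. The error term in the drift of each is controlled by the gain in the other, and a weighted sum of the two decreases.

Section~\ref{sec:expander} carries this out and proves Theorem~\ref{thm:expander}. Section~\ref{sec:simulate} shows that, on expanders, flips simulate switches at the cost of only a constant factor. Theorem~\ref{thm:main} is proved in Section~\ref{sec:complete}. The remainder of this section reviews earlier work and sets up notation.

\subsection{Notation, terminology and history}

Feder, Guetz, Mihail and Saberi~\cite{FGMS} gave the first polynomial bound on the mixing time of the flip chain. They compared it with the switch chain, which had been analysed by Cooper, Dyer and Greenhill~\cite{CDG}. A more efficient comparison in~\cite{CDGH} gives $O(\Delta^{36}n^{16}\log n)$ for even $\Delta\ge4$. This is the best published bound that we know.

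More is known about the time needed to produce an expander, for slight variants of the chain and growing degree. Allen-Zhu, Bhaskara, Lattanzi, Mirrokni and Orecchia~\cite{ABLMO} proved that $O(\Delta^2n^2\sqrt{\log n})$ steps suffice if $\Delta=\Omega(\log n)$. Giakkoupis~\cite{Gia} reduced this to $O(\Delta n\log^2n)$ if $\Delta=\Omega(\log^2n)$. Neither result applies to constant degree, or shows that the graph is close to uniformly distributed. Massouli\'e and Varloot~\cite{MV} obtained quasilinear mixing at constant degree for a different local process, in which a fixed cycle and half of the other edges are held still while the rest move.

The switch chain is better understood. Tikhomirov and Youssef~\cite{TY} found its relaxation time on sparse regular bipartite graphs, and its log-Sobolev constant when the degree is fixed. Robertson~\cite{Rob} recently proved that on simple graphs with $m\ge C\Delta^8$ edges it has relaxation time $O(m)$ and mixing time $O(\Delta^2m\log m)$.

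We borrow several ideas. Spectral potentials for the flip chain, and the formula for the mean change of the Laplacian at an edge, come from~\cite{ABLMO}. Comparing a Laplacian determinant with its value on the regular tree is familiar from the enumeration of spanning trees~\cite{McKay} and from the Ihara zeta function~\cite{Bass}. The vertex which slides through the graph in Section~\ref{sec:simulate} is the ``bubble'' of~\cite{CDGH}. Section~\ref{sec:complete} is in the spirit of the spectral profile~\cite{GMT}, and the Appendix adapts the martingale method of Lee and Yau~\cite{LY}.

Let $\OS$ be the set of simple $\Delta$-regular graphs on $[n]$, and let $\OF\subseteq\OS$ consist of the connected ones. We write $N(v)$ and $N[v]$ for open and closed neighbourhoods, and put $q=\Delta-1$. The degree is always assumed to be large. The letters $C$ and $\kappa$ denote positive constants which may change from line to line, and $X\lesssim Y$ means $X\le CY$. These constants never depend on $n$, $\Delta$ or $\Delta_0$. Except in Section~\ref{sec:expander}, we assume the hypotheses of Theorem~\ref{thm:main}, and $o(1)$ denotes a quantity which tends to zero as $\Delta_0\to\infty$, uniformly in everything else.

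\subsection{Graph-theoretical preliminaries}

Let $G\in\OS$ have adjacency matrix $A$ and Laplacian $L=\Delta I-A$, and put
\[
B=\frac{A+I}{\Delta+1}=I-\frac{L}{\Delta+1}.
\]
Let $x_{uv}=\one_u-\one_v$. Fix an orientation of each edge $e=bc$ and write $x_e=x_{bc}$, so that $L=\sum_ex_ex_e\T$.

A \emph{3-walk at} $e$ is a sequence $p=(a,b,c,d)$ with $a\in N(b)\setminus\{c\}$ and $d\in N(c)\setminus\{b\}$. It is \emph{open} if neither $ac$ nor $bd$ is an edge, and \emph{blocked} otherwise. If $e$ lies in $t_e$ triangles and $m_e=q-t_e$, then $m_e^2$ of the $q^2$ 3-walks at $e$ are open. The flip on an open 3-walk $p$ produces a graph $G^p$, with Laplacian $L^p$. When $p$ is understood we write
\[
x=x_{bc},\qquad y=x_{ad}=x_{ab}+x_{bc}+x_{cd}.
\]

\begin{lem}\label{lem:basic}
Let $e=bc$ be an edge of $G\in\OS$.
\begin{enumerate}
\item[\emph{(i)}] The sum of $y$ over all 3-walks at $e$ is $q(\Delta+1)Bx$, and the sum over the open ones is $m_e(\Delta+1)Bx$. Also $x\T Bx=0$ and $x\T B^2x=2m_e/(\Delta+1)^2$.
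\item[\emph{(ii)}] If $p$ is open then $L^p=L+xy\T+yx\T$ and $L/5\preceq L^p\preceq5L$.
\item[\emph{(iii)}] For a symmetric matrix $X$,
\[
\det\bigl(I+X(xy\T+yx\T)\bigr)=\rho(x\T Xx,\,x\T Xy,\,y\T Xy),
\]
where $\rho(\alpha,\beta,\gamma)=(1+\beta)^2-\alpha\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from $(\Delta+1)Bx=\one_{N(b)\setminus N[c]}-\one_{N(c)\setminus N[b]}$. The identity in (ii) follows by expanding $x_{ac}=x_{ab}+x$ and $x_{bd}=x+x_{cd}$. Since $\alpha^2+\beta^2+\gamma^2\le2(\alpha+\beta)^2+5\beta^2+2(\beta+\gamma)^2$ for all reals, we have $L\preceq5L^p$. The other inequality follows by reversing the flip. Part (iii) reduces to a $2\times2$ determinant.
\end{proof}

For a function $X$ of 3-walks put $\av X=\Delta^{-2}\sum_pX_p$. We write $\avo X$ and $\avb X$ when the sum is restricted to open and to blocked 3-walks. Given nonnegative weights $r$ on the edges and $\sigma$ on the vertices, put $r_p=r_{ab}+r_{bc}+r_{cd}$ and $\sigma_p=\sigma_a+\sigma_b+\sigma_c+\sigma_d$. By regularity,
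\begin{equation}\label{eq:count}
\av{r_p}\le3\sum_er_e,\qquad\av{\sigma_p^2}\le8\Delta\sum_v\sigma_v^2.
\end{equation}

\subsection{The switch and flip Markov chains}

We use the flip chain of~\cite{CDGH}. One step chooses an edge $bc$, a vertex $a\in N(b)$ and a vertex $d\in N(c)$ uniformly at random. It performs the flip if $(a,b,c,d)$ is an open 3-walk, and otherwise does nothing. Let $(G_t)$ denote the chain and $P$ its transition matrix, which is symmetric. The rule makes sense on all of $\OS$, and $\OF$ is closed under it. We put $\cL=\frac12\Delta n\,(P-I)$, so that
\[
\cL f(G)=\avo{f(G^p)-f(G)}.
\]

\begin{lem}\label{lem:psd}
The matrix $P$ is positive semidefinite.
\end{lem}

\begin{proof}
Flips at $e=bc$ preserve $e$ and $m_e$, and they act on the set $N(b)\setminus N[c]$ as moves in the Johnson graph $J(2m_e,m_e)$. Given that $e$ is chosen, each such move has probability $\Delta^{-2}$. The largest Laplacian eigenvalue of this Johnson graph is $m_e(m_e+1)<\Delta^2$. Hence $P$ is a sum of positive semidefinite matrices, one for each pair $\{b,c\}$.
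\end{proof}

Let $\pi$ be the uniform distribution on $\OS$. Expectations, norms and inner products of functions on $\OS$ are taken with respect to $\pi$, and $\Ent(g)=\E[g\log g]-\E g\log\E g$. The Dirichlet forms for flips and for switches are
\begin{align*}
\EF(f)&=-\E[f\,\cL f]=\tfrac12\,\E\,\avo{(f(G^p)-f(G))^2},\\
\ES(f)&=\frac1{\Delta n}\,\E\sum_{G'\sim G}\bigl(f(G')-f(G)\bigr)^2,
\end{align*}
where $G'\sim G$ means that $G'$ and $G$ differ by a switch. We need the following approximate Poincar\'e and log-Sobolev inequalities for switches. They are proved in the Appendix.

\begin{lem}\label{lem:switch}
For every $f\ge0$ on $\OS$ with $\|f\|_2\le1$,
\[
\E\bigl(f-\|f\|_2\bigr)^2\lesssim\ES(f)+o(1),\qquad\Ent(f^2)\lesssim\bigl(\ES(f)+o(1)\bigr)\log n.
\]
\end{lem}

\section{Reaching an expander}\label{sec:expander}

In this section $G$ is connected and $n>\Delta$ is arbitrary. Let $0<\lambda_2\le\dots\le\lambda_n$ be the nonzero eigenvalues of $L$, and recall that $\lambda_2\ge n^{-2}$. Fix a small constant $\theta\le10^{-3}$. Constants may depend on $\theta$ unless we say otherwise, and $\Delta$ is large in terms of $\theta$.

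\subsection{Small eigenvalues and short cycles}

Let $\chi(\lambda)$ equal $1$ for $\lambda\le(1-3\theta)(\Delta+1)$, equal $0$ for $\lambda\ge(1-2\theta)(\Delta+1)$, and be linear in between. Define
\[
R=\sum_{i\ge2}\chi(\lambda_i),\qquad K=\chi(L)L^{-1},\qquad r_e=x_e\T Kx_e,
\]
where $L^{-1}$ is taken on $\one^\perp$ and extended by zero. Thus $R$ is a smoothed count of small eigenvalues, and
\begin{equation}\label{eq:Rbig}
\mu(G)>3\theta\Delta\quad\Longrightarrow\quad R\ge1.
\end{equation}
Since $0\preceq K\preceq L^{-1}$, we have $r_e\le1$ and, for every $S\subseteq[n]$,
\begin{equation}\label{eq:lev}
\sum_er_e=R,\qquad\sum_{e'}(x_e\T Kx_{e'})^2\le r_e,\qquad\sum_{e\subseteq S}r_e\le|S|.
\end{equation}
Indeed, the first two sums are $\Tr KL$ and $x_e\T KLKx_e$. The third is the trace of $K^{1/2}(\sum_{e\subseteq S}x_ex_e\T)K^{1/2}$, a matrix of rank at most $|S|$ and norm at most $1$.

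Let $V$ be the span of the eigenvectors with $0<\lambda_i\le(1-\theta)(\Delta+1)$. Let $\Pi$ be the orthogonal projection onto $V$, and put $\sigma_v=\Pi(v,v)$.

We measure short cycles by comparison with the infinite $\Delta$-regular tree. Let $H_t(k)$ be the heat kernel of the tree between two vertices at distance $k$. The adjacency operator of the tree has norm $2\sqrt q$, so $H_t(k)\le e^{-\Delta t/2}$. For a non-backtracking walk $\omega=(v_0,\dots,v_k)$ in $G$ and $s>0$, define
\[
X_t(\omega)=e^{-tL}(v_0,v_k)-H_t(k),\qquad E_s(\omega)=\int_0^\infty e^{-st}X_t(\omega)\dd t,\qquad Z_s=s\sum_vE_s(v).
\]
The tree covers $G$, and distinct walks from a given vertex project to distinct walks. Hence $X_t(\omega)\ge0$. The resolvent of the tree is explicit, and gives
\begin{equation}\label{eq:tree}
E_s(\omega)=(L+s)^{-1}(v_0,v_k)-\frac{u^{k+1}}{1-u^2},\qquad\text{where }\ \frac1u+qu=\Delta+s,\quad 0<u<\frac1q.
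\end{equation}
Note that $0\le Z_s\le n$, and that $Z_s\to1$ as $s\to0$. We abbreviate $Z=Z_{\Delta/2}$.

\begin{lem}\label{lem:Z}
We have $\sum_et_e\lesssim\Delta^3Z$, with an absolute constant, and $\sum_v\sigma_v^2\lesssim Z$.
\end{lem}

\begin{proof}
Let $w_k$ be the number of closed walks of length $k$ at a vertex of the tree. Expanding the resolvents gives
\[
Z=\frac13\sum_v\sum_{k\ge0}\frac{A^k(v,v)-w_k}{(3\Delta/2)^k},
\]
and every term is nonnegative. The terms with $k=3$ give the first claim.

On $V$ we have $A\succeq\theta\Delta/2$, so $A^{2k}(v,v)\ge\sigma_v(\theta\Delta/2)^{2k}$. Also $w_{2k}\le(4\Delta)^k$. Put $\xi=\theta^2/9$. For large $\Delta$, the term indexed by $v$ and $2k\ge2$ is therefore at least $\sigma_v\xi^k-\xi^{2k}/2$. If $\sigma_v>0$, take the least $k\ge1$ with $\xi^k\le\sigma_v$. Then $\xi^k\ge\xi\sigma_v$, and this term is at least $\xi\sigma_v^2/2$.
\end{proof}

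\subsection{A potential for small eigenvalues}

Define
\[
F(\lambda)=\int_\lambda^\infty\chi(t)\,\frac{\mathrm dt}t,\qquad\Phi_0(G)=\sum_{i\ge2}F(\lambda_i).
\]

\begin{lem}\label{lem:oneflip}
Let $p$ be open and put $\rho_p=\rho(x\T Kx,\,x\T Ky,\,y\T Ky)$. Then $\rho_p\ge1/100$ and
\[
\Phi_0(G^p)-\Phi_0(G)\ \le\ U_p:=-\log\rho_p+C\Bigl(\frac{r_p}\Delta+\frac{\sigma_p^2}{\Delta^2}\Bigr).
\]
\end{lem}

\begin{proof}
We first reduce to the subspace $V$. Put $W=xy\T+yx\T$. The vectors $x$ and $y$ are orthogonal, each of squared length $2$, so $\|W\|=2$. For $\varphi_1\in V$ and $\varphi_2\in V^\perp\cap\one^\perp$ we have
\[
2|\varphi_2\T W\varphi_1|\le\frac{\theta\Delta}2\|\varphi_2\|^2+\zeta\bigl((x\T\varphi_1)^2+(y\T\varphi_1)^2\bigr),\qquad\zeta=\frac4{\theta\Delta}.
\]
Put $W'=W-\zeta(xx\T+yy\T)$. It follows that, on $\one^\perp$,
\[
L^p\ \succeq\ (L+\Pi W'\Pi)|_V\ \oplus\ (1-2\theta)(\Delta+1)I.
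\]
By Lemma~\ref{lem:basic}(ii), together with $xx\T\preceq L$ and $yy\T\preceq3L$, we have $W'\succeq-0.9L$. So the first block is positive definite. As $F$ is nonincreasing and vanishes on the second block, $\Phi_0(G^p)\le\Tr_VF(L+\Pi W'\Pi)$.

Write $F=g-\log$. The derivative $g'(\lambda)=(1-\chi(\lambda))/\lambda$ has Lipschitz constant $O(\Delta^{-2})$. Thus $C\lambda^2/\Delta^2-g(\lambda)$ is convex, and so is the associated trace function. Put $K'=\Pi L^{-1}-K$, which equals $g'(L)$ on $V$ and satisfies $0\preceq K'\preceq2\Pi/\Delta$. Since $\Pi W'\Pi$ has Frobenius norm $O(\sigma_p)$, we obtain
\begin{equation}\label{eq:split}
\Phi_0(G^p)-\Phi_0(G)\le\Tr(K'W')+C\sigma_p^2/\Delta^2-\Lambda(K+K'),
\end{equation}
where $\Lambda(X)=\log\det(I+XW')$.

For $0\preceq X\preceq L^{-1}$, let $\Gamma(X)$ be the $2\times2$ Gram matrix of $x,y$ with respect to $X$. Its entries are bounded by $3$, and
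\[
\Lambda(X)=\log\det\bigl(I+J\,\Gamma(X)\bigr),\qquad J=\begin{pmatrix}-\zeta&1\\1&-\zeta\end{pmatrix}.
\]
The determinant is at least $1/100$, because $X^{1/2}W'X^{1/2}\succeq-0.9I$ has rank at most two. This remains true if $\zeta$ is decreased to $0$, which gives $\rho_p\ge1/100$. Hence $\Lambda$ has bounded second derivatives as a function of $\Gamma$, and its derivative at $0$ in the direction $\Gamma(K')$ is $\Tr(K'W')$. Now $\|\Gamma(K)\|\lesssim r_p$ and $\|\Gamma(K')\|\lesssim\sigma_p/\Delta\lesssim1/\Delta$, so
\[
\Lambda(K+K')=\Lambda(K)+\Tr(K'W')+O\bigl(r_p/\Delta+\sigma_p^2/\Delta^2\bigr).
\]
Finally $\Lambda(K)=\log\rho_p+O(\zeta r_p)$. Substituting into~\eqref{eq:split} completes the proof.
\end{proof}

\begin{lem}\label{lem:drift0}
We have $\avo{U_p}\le-\kappa R+CZ/\Delta$ and $\avo{U_p^2}\lesssim R+Z/\Delta$. Also $|U_p|\lesssim1$.
\end{lem}

\begin{proof}
Since $|\log\rho_p|\lesssim r_p\le3$, the last two claims follow from~\eqref{eq:count}, \eqref{eq:lev} and Lemma~\ref{lem:Z}. For the first, the same estimates show that it suffices to prove
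\begin{equation}\label{eq:goal}
\avo{\log\rho_p}\ge\kappa R-CR/\Delta.
\end{equation}

Let $p$ be open at $e=bc$. Put $z=x_{ab}+x_{cd}$, so that $y=x+z$, and let $\beta=x\T Ky$. Expanding,
\[
\rho_p=1+2\beta+(x\T Kz)^2-r_e\,z\T Kz.
\]
As $z\T Kz\le(\sqrt{r_{ab}}+\sqrt{r_{cd}})^2$, we have both $z\T Kz\le\frac32+3\min(r_{ab},r_{cd})$ and $z\T Kz\le2r_p$.

Put $\tilde r_e=x\T KBx$. We have $B\succeq2\theta$ on the range of $K$, and $r_e-\tilde r_e=x\T\chi(L)x/(\Delta+1)$. Thus
\[
2\theta r_e\le\tilde r_e\le r_e,\qquad r_e-\tilde r_e\le2/\Delta.
\]
Combining these bounds gives $\rho_p\ge1+\tilde r_e/2+2w_p-\epsilon_p$, where
\[
w_p=\beta-\tilde r_e,\qquad\epsilon_p=3r_e\min(r_{ab},r_{cd})+4r_p/\Delta.
\]
Divide by $1+\tilde r_e/2$, and use $\log\max(1+t,1/150)\ge t-Ct^2$. We obtain
\begin{equation}\label{eq:logrho}
\log\rho_p\ge\frac{\tilde r_e}3+\frac{2w_p}{1+\tilde r_e/2}-C(w_p^2+\epsilon_p).
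\end{equation}
We now sum the terms of~\eqref{eq:logrho} over open 3-walks.

By Lemma~\ref{lem:basic}(i), the sum of $w_p$ over the open 3-walks at $e$ is $m_e(\Delta+1-m_e)\tilde r_e\ge0$. So the second term can be discarded.

Next, $w_p=x\T Kz+(r_e-\tilde r_e)$, so $w_p^2\lesssim(x\T Kx_{ab})^2+(x\T Kx_{cd})^2+r_e/\Delta$. The second bound in~\eqref{eq:lev} gives $\av{w_p^2}\lesssim R/\Delta$.

For $\epsilon_p$, put $h_v=\Delta^{-1}\sum_{e\ni v}r_e$. The third bound in~\eqref{eq:lev}, applied to the sets $\{v:h_v>t\}$ and integrated over $t$, gives
\[
\av{r_e\min(r_{ab},r_{cd})}\le\sum_{e=bc}r_e\min(h_b,h_c)\le\sum_vh_v=\frac{2R}\Delta.
\]
Hence $\av{\epsilon_p}\lesssim R/\Delta$.

It remains to bound $\avo{\tilde r_e}\ge2\theta\sum_e(m_e/\Delta)^2r_e$ from below. Suppose that $m_e\le\theta^2\Delta/8$. Write
\[
(\Delta+1)Bx=m_ex+\sum_{a\in N(b)\setminus N[c]}x_{ab}+\sum_{d\in N(c)\setminus N[b]}x_{cd},
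\]
and take the seminorm defined by $K$. By the triangle and Cauchy--Schwarz inequalities,
\[
(2\theta\Delta-m_e)\sqrt{r_e}\le\sqrt{2m_e\Delta(h_b+h_c)},
\]
and so $r_e\le(h_b+h_c)/4$. The sum of $r_e$ over all such edges is therefore at most $\frac14\Delta\sum_vh_v=R/2$. The other edges give $\avo{\tilde r_e}\ge\theta^5R/64$, which proves~\eqref{eq:goal}.
\end{proof}

\subsection{A potential for short cycles}

For $0<s\le\Delta/2$ define
\begin{equation}\label{eq:Psi}
\Psi_s(G)=\int_0^\infty\frac{1-e^{-st}}t\Bigl(\sum_vX_t(v)-1\Bigr)\dd t.
\end{equation}
By Frullani's integral, $\Psi_s(G)$ differs from $\sum_{i\ge2}\bigl(\log(\lambda_i+s)-\log\lambda_i\bigr)$ by a number which does not depend on $G$. Write $\partial_p\Psi_s=\Psi_s(G^p)-\Psi_s(G)$.

\begin{lem}\label{lem:driftPsi}
With constants which do not depend on $\theta$, we have
\[
\avo{\partial_p\Psi_s}\le-Z_s+C(\theta+\Delta^{-1/2})Z+C(R+1).
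\]
Moreover $\avo{(\partial_p\Psi_s)^2}\lesssim R+Z/\Delta$ and $|\partial_p\Psi_s|\lesssim1$.
\end{lem}

\begin{proof}
For any 3-walk $p$, open or not, put
\[
\alpha=x\T(L+s)^{-1}x,\qquad\beta=x\T(L+s)^{-1}y,\qquad\gamma=y\T(L+s)^{-1}y.
\]
As $x,y\perp\one$, these have limits as $s\to0$. We allow $s=0$ in this sense, with $u=1/q$ and $Z_0=1$, and show the value of $s$ as a superscript where necessary. By~\eqref{eq:tree}, the corresponding values in the tree are
\[
\alpha_*=\frac{2u}{1+u},\qquad\beta_*=\frac{2u^2}{1+u},\qquad\gamma_*=\frac{2u(1+u+u^2)}{1+u}.
\]
Each is $O(1/\Delta)$, and direct calculation gives $\rho(\alpha_*,\beta_*,\gamma_*)=1$. The deviations from these values are
\begin{align*}
\hat\alpha&=E_s(b)+E_s(c)-2E_s(bc),\\
\hat\beta&=E_s(ab)+E_s(cd)-E_s(abc)-E_s(bcd),\\
\hat\gamma&=E_s(a)+E_s(d)-2E_s(abcd).
\end{align*}
Put $\delta=|\hat\alpha|+|\hat\beta|+|\hat\gamma|\lesssim1$ and
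\[
\ell=2(1+\beta_*)\hat\beta-\gamma_*\hat\alpha-\alpha_*\hat\gamma=2\hat\beta+O(\delta/\Delta).
\]
Then $\rho(\alpha,\beta,\gamma)=1+\ell+\hat\beta^2-\hat\alpha\hat\gamma$. If $p$ is open, Lemma~\ref{lem:basic} shows that this is the factor by which the flip multiplies $\prod_{i\ge2}(\lambda_i+s)$, and that it lies in $[1/25,25]$. Hence
\begin{equation}\label{eq:lin}
\partial_p\Psi_s=\ell^s-\ell^0+O\bigl((\delta^s)^2+(\delta^0)^2\bigr).
\end{equation}

\emph{The linear term.} For $s>0$, let $\bar E_k$ be the mean of $E_s$ over non-backtracking walks of length $k$, so that $s\bar E_0=Z_s/n$. No such walk of length one or two is closed. Subtracting the resolvent equations for $G$ and for the tree, and averaging, therefore gives
\[
\Delta(\bar E_1-\bar E_0)=s\bar E_0,\qquad q(\bar E_{k+1}-\bar E_k)=s\bar E_k+\bar E_k-\bar E_{k-1}\quad(k=1,2).
\]
Thus $\bar E_3\lesssim\bar E_0$, and the three differences $\bar E_{k+1}-\bar E_k$ lie between $Z_s/(\Delta n)$ and $CZ_s/(\Delta n)$. There are $\Delta nq^2/2$ 3-walks, so
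\[
\av\ell=\frac{nq^2}\Delta\Bigl(-2(1+\beta_*)(\bar E_2-\bar E_1)+\gamma_*(\bar E_1-\bar E_0)+\alpha_*(\bar E_3-\bar E_0)\Bigr).
\]
Consequently $-CZ_s\le\av{\ell^s}\le-Z_s$. This persists in the limit $s\to0$, and so
\begin{equation}\label{eq:linear}
\av{\ell^s-\ell^0}\le-Z_s+C.
\end{equation}

\emph{The quadratic term.} Let $Y_p=\Delta\sum_\omega E_{\Delta/2}(\omega)$, summed over the ten subwalks $\omega$ of $p$. The bound $\bar E_k\lesssim\bar E_0$ gives $\av{Y_p}\lesssim\Delta Z$.

Write $\hat\alpha,\hat\beta,\hat\gamma$ as integrals of the $X_t(\omega)$, and split them at a time $t_1\ge0$. Since $X_t\ge0$, the range $t\le t_1$ contributes $O(e^{\Delta t_1/2}Y_p/\Delta)$. For $t>t_1$ we bound the graph and the tree separately. On $\one^\perp$ we have
\[
\int_{t_1}^\infty e^{-tL}\dd t\preceq K+\frac2\Delta e^{-\Delta t_1/2}I,
\]
because $\chi=1$ on $(0,\Delta/2]$. Also $H_t(k)\le e^{-\Delta t/2}$. So this range contributes $O(r_p+e^{-\Delta t_1/2}/\Delta)$. Choose $e^{-\Delta t_1/2}=\min(1,\sqrt{Y_p})$; if $t_1=0$, the first range is empty. Uniformly in $0\le s\le\Delta/2$, we get
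\begin{equation}\label{eq:delta}
\delta\lesssim r_p+\sqrt{Y_p}/\Delta,\qquad\av{\delta^2}\lesssim R+Z/\Delta.
\end{equation}
With~\eqref{eq:lin}, this proves the last two claims of the lemma.

\emph{Blocked walks.} The sum in~\eqref{eq:linear} includes the blocked 3-walks, so we must bound $\avb{\ell^0-\ell^s}$ from above. At most $2qt_e$ of the 3-walks at $e$ are blocked, so $\avb1\lesssim\Delta^2Z$ by Lemma~\ref{lem:Z}. By~\eqref{eq:delta} and Cauchy--Schwarz,
\begin{equation}\label{eq:bl1}
\avb{\delta/\Delta}\lesssim R/\Delta+\Delta^{-2}\sqrt{\avb1\av{Y_p}}\lesssim R/\Delta+\Delta^{-1/2}Z.
\end{equation}
It remains to treat $\hat\beta$. By Lemma~\ref{lem:basic}(i), its sum over the blocked 3-walks at $e$ is
\[
t_e\bigl((\Delta+1)\,x\T(L+s)^{-1}Bx-(q+m_e)\beta_*\bigr).
\]
Put $\nu=(\Delta+1)/(\Delta+1+s)\le1$ and $g(t)=t^3/(1-t)$. Then
\[
(\Delta+1)(L+s)^{-1}B=\nu B+\nu^2B^2+g(\nu B),\qquad\beta_*=\frac{2\nu^2}{(\Delta+1)^2}+O(\Delta^{-3}).
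\]
By Lemma~\ref{lem:basic}(i) again, the sum equals
\[
t_e\Bigl(-\frac{2q\nu^2}{(\Delta+1)^2}+x\T g(\nu B)x+O(\Delta^{-2})\Bigr).
\]
Subtract this from its value at $s=0$, where $\nu=1$. The first terms give a nonpositive contribution. The function $g$ is increasing on $(-1,1)$. So $g(t)-g(\nu t)$ is at most $0$ for $t\le0$, at most $6\theta t^2$ for $0\le t\le3\theta$, and at most $1/(1-t)$ for $t\ge3\theta$. The last range corresponds to eigenvalues of $L$ with $\chi=1$. Hence
\[
x\T\bigl(g(B)-g(\nu B)\bigr)x\le6\theta\,x\T B^2x+(\Delta+1)r_e\le12\theta/\Delta+(\Delta+1)r_e.
\]
Summing over $e$, and using $t_e\le q$ and Lemma~\ref{lem:Z}, we find
\begin{equation}\label{eq:bl2}
\avb{\hat\beta^0-\hat\beta^s}\le R+C(\theta+1/\Delta)Z.
\end{equation}
The first claim follows from \eqref{eq:lin}--\eqref{eq:bl2}.
\end{proof}

\subsection{Combining the potentials}

Take $\theta$ small enough, and then $\Delta$ large enough, that the coefficient of $Z$ in Lemma~\ref{lem:driftPsi} is at most $1/4$. Put $s_1=\Delta/2$, $s_2=\Delta/(2\log n)$, and
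\[
D=R+\Delta^{-1/2}(Z+Z_{s_2})\le3n.
\]

\begin{lem}\label{lem:lyap}
There is a function $\Phi$ on $\OF$ with $\Phi_0\le\Phi\lesssim(D+\Delta^{-1/2})\log n$, and a constant $\kappa_0>0$, such that
\begin{equation}\label{eq:lyap}
\cL\Phi\ \le\ \frac{\cL e^{\kappa_0\Phi}}{\kappa_0e^{\kappa_0\Phi}}\ \le\ -\kappa D+C\Delta^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
Since $\chi$ is nonincreasing and $\lambda_2\ge n^{-2}$, we have $0\le\Phi_0\lesssim R\log n$.

To bound $\Psi_s$, split the integral~\eqref{eq:Psi} at $t_0=4\Delta^{-1}\log n$. The range $t\le t_0$ contributes at least $-st_0\ge-2\log n$. As $s_2t_0=2$, it contributes at most
\[
s\int_0^{t_0}\sum_vX_t(v)\dd t\le e^2Z_{s_2}\log n.
\]
For $t>t_0$, write $\sum_vX_t(v)-1=\sum_{i\ge2}e^{-t\lambda_i}-nH_t(0)$. The tree term and the eigenvalues above $\Delta/2$ contribute $O(1)$ in total. There are at most $R$ other eigenvalues, and each contributes between $0$ and $C\log n$. Hence
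\[
-C_1\log n\le\Psi_s\lesssim(R+Z_{s_2}+1)\log n
\]
for a constant $C_1$, and the function
\[
\Phi=\Phi_0+\Delta^{-1/2}\bigl(\Psi_{s_1}+\Psi_{s_2}+2C_1\log n\bigr)
\]
has the stated size.

The increment of $\Phi$ under an open flip is at most $U'_p=U_p+\Delta^{-1/2}(\partial_p\Psi_{s_1}+\partial_p\Psi_{s_2})$. Lemmas~\ref{lem:drift0} and~\ref{lem:driftPsi} give
\[
\avo{U'_p}\le-\kappa R+\frac{CZ}\Delta+\frac{-Z/2-Z_{s_2}+CR+C}{\sqrt\Delta}.
\]
For large $\Delta$ this is at most $-\kappa D+C\Delta^{-1/2}$, after decreasing $\kappa$. The same lemmas give $|U'_p|\lesssim1$ and $\avo{U_p'^{\,2}}\lesssim D$. Now~\eqref{eq:lyap} follows, for small $\kappa_0$, from the inequalities $t\le e^t-1$ and, for $|t|\le1$, $e^t-1\le t+t^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expander}]
Take $\theta\le\eta/3$. If $\mu(G)>3\theta\Delta$ then $D\ge1$ by~\eqref{eq:Rbig}, and also $\Phi\ge F((1-3\theta)(\Delta+1))\ge\kappa$. At every such graph, Lemma~\ref{lem:lyap} gives $\cL\Phi\le-\kappa\Phi/\log n$ for large $\Delta$. Since $\Phi(G_0)\lesssim n\log n$, the probability that $G_0,\dots,G_t$ are all of this kind is at most
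\[
Cn\log n\,\exp\Bigl(-\frac{\kappa t}{\Delta n\log n}\Bigr).
\]
The theorem follows.
\end{proof}

From now on $\theta$ is a fixed absolute constant. We shall also need the fact that the chain spends most of its time at expanders.

\begin{lem}\label{lem:average}
If $G_0\in\OF$ and $T\ge C\Delta n\log^2n$, then
\[
\frac1T\sum_{t=T}^{2T-1}\Prob\bigl(\mu(G_t)>\Delta/300\bigr)\lesssim\Delta^{-1/2}.
\]
\end{lem}

\begin{proof}
Lemma~\ref{lem:lyap} gives $\cL\Phi\le-\kappa\Phi/\log n+C\Delta^{-1/2}$ everywhere on $\OF$. Hence $\E\Phi(G_T)\lesssim\Delta^{-1/2}\log n$. Summing~\eqref{eq:lyap} over $T\le t<2T$ and using $\Phi\ge0$ gives
\[
\sum_{t=T}^{2T-1}\E R(G_t)\lesssim\Delta n\,\E\Phi(G_T)+T\Delta^{-1/2}\lesssim T\Delta^{-1/2}.
\]
Now apply~\eqref{eq:Rbig}, recalling that $3\theta\le1/300$.
\end{proof}

\section{Simulating switches on an expander}\label{sec:simulate}

Let $\psi(G)$ equal $1$ if $\mu(G)\le\Delta/300$, equal $0$ if $\mu(G)\ge\Delta/100$, and be linear in $\mu(G)$ in between. This section proves the following comparison.

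\begin{lem}\label{lem:compare}
For every function $f$ on $\OS$, we have $\ES(\psi f)\lesssim\EF(f)+\Delta^{-2}\|f\|_2^2$.
\end{lem}

\subsection{Sliding a vertex}

A \emph{frame} is a pair $(H,w)$, where $H$ is a simple graph on $[n]$ with $\mu(H)\le\Delta/4$, in which $w$ has degree $\Delta-2$ and all other vertices have degree $\Delta$. Its \emph{core} is the largest induced subgraph of $H$ which avoids $N_H[w]$ and has minimum degree at least $\Delta/2$. For an edge $e=uv$ of the core, let $H^e\in\OS$ be obtained by replacing $uv$ with $uw$ and $wv$. For any two edges $e,e'$ of the core, we call the passage from $H^e$ to $H^{e'}$ a \emph{slide}.

If $e=uv$ and $e'=vu'$ are adjacent, the slide is the flip on $(u,w,v,u')$. So flips move $w$ around the line graph of the core, while the frame stays fixed.

\begin{lem}\label{lem:slide}
For every $f$,
\[
\frac1{|\OS|}\sum_{(H,w)}\ \sum_{e,e'}\bigl(f(H^e)-f(H^{e'})\bigr)^2\lesssim n\Delta^2\,\EF(f),
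\]
where the inner sum is over all pairs of edges of the core.
\end{lem}

\begin{proof}
Fix a frame and put $\varphi(e)=f(H^e)$. Let $\bar\varphi(v)$ be the mean of $\varphi$ over the core edges at $v$. Let $Q$ be the sum of $(\varphi(e)-\varphi(e'))^2$ over ordered pairs of adjacent core edges. Degrees in the core are at least $\Delta/2$, so
\[
\sum_v\sum_{e\ni v}\bigl(\varphi(e)-\bar\varphi(v)\bigr)^2\le\frac Q\Delta,\qquad\text{and hence}\qquad\sum_{uv}\bigl(\bar\varphi(u)-\bar\varphi(v)\bigr)^2\le\frac{2Q}\Delta.
\]
By interlacing, the second smallest Laplacian eigenvalue of the core is at least $\Delta/2-\mu(H)\ge\Delta/4$. So there is a number $\varphi_0$ with $\sum_v(\bar\varphi(v)-\varphi_0)^2\le8Q/\Delta^2$. It follows that $\sum_e(\varphi(e)-\varphi_0)^2\lesssim Q/\Delta$, and that $\sum_{e,e'}(\varphi(e)-\varphi(e'))^2\lesssim nQ$.

The graph $H^e$ and the walk $(u,w,v,u')$ determine $H,w,e,e'$. So the sum of $Q$ over all frames is $O(|\OS|\,\Delta^2\,\EF(f))$.
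\end{proof}

\subsection{Bounding the congestion}

\begin{lem}\label{lem:congestion}
For every $f$,
\[
\frac1{\Delta n}\,\E\Bigl[\one\{\mu(G)\le\Delta/100\}\sum_{G'\sim G}\bigl(f(G')-f(G)\bigr)^2\Bigr]\lesssim\EF(f).
\]
\end{lem}

\begin{proof}
Let $\mu(G)\le\Delta/100$, and let $G'$ be obtained by switching $ab,cd$ to $ac,bd$. Choose a vertex $w$ at distance at least three from $a,b,c,d$. There are at least $n/2$ choices.

Let $X$ be the set of vertices with more than $\Delta/4$ neighbours in $N[w]$. We claim that $|X|<\Delta/10$. If not, let $S$ be the union of $N[w]$ with $\lceil\Delta/10\rceil$ vertices of $X$. Then $|S|\le2\Delta$, and
\[
\frac{\Delta^2}{40}\le\one_S\T A\one_S\le\frac\Delta{100}|S|+\frac\Delta n|S|^2\le\frac{\Delta^2}{50}+\frac{4\Delta^3}n,
\]
which is false. Note also that $a,b,c,d\notin X$.

Choose distinct $u_1,v_1,u_2,v_2\in N(w)\setminus X$ such that $u_1v_1$ and $u_2v_2$ are not edges. There are at least $(\Delta/2)^4$ choices. To \emph{move $w$ from $uv$ to $u'v'$} means to replace $uw,wv$ by $uv$, which gives an intermediate graph $H$, and then to replace $u'v'$ by $u'w,wv'$. Starting at $G$, move $w$
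\begin{center}
from $u_1v_1$ to $ab$,\qquad from $u_2v_2$ to $cd$,\qquad from $ac$ to $u_2v_2$,\qquad from $bd$ to $u_1v_1$.
\end{center}
All the graphs produced are simple, and the last one is $G'$.

Each of these moves is a slide. Indeed, its intermediate graph $H$ differs from $G$ in $O(1)$ edges, so $\mu(H)\le\Delta/4$. Every vertex outside $X\cup N_H[w]$ has at least $\Delta-\Delta/4-\Delta/10-O(1)\ge\Delta/2$ neighbours in $H$ outside this set. Thus all such vertices lie in the core, and they include the ends of both edges involved in the move.

We have now simulated the switch by four slides in at least $n\Delta^4/32$ ways. Conversely, suppose that a slide $(H,w,e,e')$ and its position in the sequence are given. Up to $O(1)$ choices, this determines four of the eight vertices $a,b,c,d,u_1,v_1,u_2,v_2$. In the graph $H^{e'}$, two of the other four are neighbours of $w$, and the remaining two are adjacent. Once all eight are known we can recover $G$. So each slide occurs in $O(n\Delta^3)$ simulations.

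Apply Cauchy--Schwarz along each simulation, and average over the simulations of each switch. The expectation in the statement is then at most $C/\Delta$ times the left side of Lemma~\ref{lem:slide}, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
By symmetry we need only consider switches with $\mu(G)\ge\mu(G')$. Write
\[
(\psi f)(G)-(\psi f)(G')=\psi(G')\bigl(f(G)-f(G')\bigr)+f(G)\bigl(\psi(G)-\psi(G')\bigr).
\]
The first term vanishes unless $\mu(G')\le\Delta/100$, so Lemma~\ref{lem:congestion} bounds its contribution.

For the second, let $\varphi\perp\one$ be a unit eigenvector of $G$ with eigenvalue $\mu(G)$. Using it as a test vector for $G'$ gives
\[
0\le\mu(G)-\mu(G')\le2(\varphi_a\varphi_b+\varphi_c\varphi_d-\varphi_a\varphi_c-\varphi_b\varphi_d).
\]
Summed over all pairs of oriented edges $ab$, $cd$, the square of the right side is $O(\Delta n+\Delta^2)=O(\Delta n)$. Since $\psi$ is a $(150/\Delta)$-Lipschitz function of $\mu$, the second term contributes $O(\Delta^{-2}\|f\|_2^2)$.
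\end{proof}

\section{Completing the analysis}\label{sec:complete}

We cannot apply a log-Sobolev inequality at every step, since the comparison holds only on expanders. Instead we find one time at which the density of $G_t$ has small Dirichlet form and $G_t$ is probably an expander. Write $\log_+z=\max(\log z,0)$, and put
\[
h(z)=\Bigl(\frac z{1+\log_+z/\log n}\Bigr)^{1/2}.
\]

\begin{lem}\label{lem:energy}
Let $f_t$ be the density of $G_t$ with respect to $\pi$. For every $G_0$,
\[
\sum_{t\ge0}\EF\bigl(h(f_t)\bigr)\le3\Delta n\log^2n.
\]
\end{lem}

\begin{proof}
Define a convex function $\phi\ge0$ on $[0,\infty)$ by $\phi(1)=\phi'(1)=0$ and $\phi''(z)=h(z)^2/z^2$. Then $\phi\le1$ on $[0,1]$, while for $z\ge1$,
\[
\phi(z)\le z\phi'(z)=z\log n\,\log(1+\log z/\log n).
\]
Since $|\OS|\le n^{\Delta n}$, we have $\E\phi(f_0)\le3\log^2n$.

The function $h$ is increasing and $h(z)/z$ is decreasing. So for $z>0$ and $z'\ge0$, with $z_+=\max(z,z')$,
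\[
\phi(z')-\phi(z)-\phi'(z)(z'-z)\ge\frac12\,\frac{h(z_+)^2}{z_+^2}(z'-z)^2\ge\frac12\bigl(h(z')-h(z)\bigr)^2.
\]
Take $z=f_{t+1}(G)=Pf_t(G)$ and $z'=f_t(G')$, and average over $G\sim\pi$ and $G'\sim P(G,\cdot)$. (If $z=0$ then $z'=0$, and there is no contribution.) The linear term vanishes. Given $G$, the mean of $(h(z')-h(z))^2$ is at least the variance of $h(z')$. Writing $h_t=h(f_t)$ and using Lemma~\ref{lem:psd}, we obtain
\[
\E\phi(f_t)-\E\phi(f_{t+1})\ge\tfrac12\E\bigl[h_t(I-P^2)h_t\bigr]\ge\tfrac12\E\bigl[h_t(I-P)h_t\bigr]=\frac{\EF(h_t)}{\Delta n}.
\]
Now sum over $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Upper bound on the mixing time.} Let $G_0\in\OF$ and $T=\lceil\Delta_0\Delta n\log^2n\rceil$. By Lemmas~\ref{lem:average} and~\ref{lem:energy}, there is a time $t\in[T,2T)$ with
\[
\EF\bigl(h(f_t)\bigr)=o(1),\qquad\Prob\bigl(\psi(G_t)<1\bigr)=o(1).
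\]
Put $g=\psi\,h(f_t)$. Then $g^2\le f_t$, so $\|g\|_2\le1$. Lemma~\ref{lem:compare} gives $\ES(g)=o(1)$, and Lemma~\ref{lem:switch} gives
\begin{equation}\label{eq:g}
\E\bigl(g-\|g\|_2\bigr)^2=o(1),\qquad\E\bigl[g^2\log_+g^2\bigr]\le\Ent(g^2)+1=o(1)\log n.
\end{equation}
Where $\psi=1$, we have $f_t-g^2=g^2\log_+f_t/\log n$ and $\log_+f_t\le2\log_+g^2$. Hence
\[
\|f_t-g^2\|_1\le\Prob\bigl(\psi(G_t)<1\bigr)+\frac2{\log n}\,\E\bigl[g^2\log_+g^2\bigr]=o(1).
\]
In particular $\|g\|_2=1-o(1)$. The first part of~\eqref{eq:g} now gives $\|g-1\|_2=o(1)$, and so $\|f_t-1\|_1=o(1)$.

For large $\Delta_0$, the law of $G_{2T}$ is therefore within total variation distance $1/8$ of $\pi$. Thus the laws of $G_{2T}$ from any two connected starting graphs are within $1/4$ of each other. The maximum of this distance over pairs of starting states is submultiplicative in time, and it bounds the distance to stationarity~\cite[Chapter~4]{LP}. Hence $\tau(\varepsilon)\le2T\lceil\log_4\varepsilon^{-1}\rceil$.

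\emph{Lower bound on the mixing time.} Let $S_t$ count the edges of $G_0$ which have not been deleted by time $t$. One step reduces $S_t$ by at most two, and it does so with probability at most $4S_t/(\Delta n)$. For $n^{3/4}\le k\le\Delta n/2$, passing from $k$ to $k/2$ needs at least $k/5$ reductions. By the Chernoff bound, this takes more than $\Delta n/40$ steps with probability $1-e^{-\Omega(k)}$. There are $\Omega(\log n)$ such halvings, so $S_t\ge n^{3/4}$ with probability $1-o(1)$ for all $t\le\kappa\Delta n\log n$.

In a uniform element of $\OF$, each pair is an edge with probability $\Delta/(n-1)$. The expected number of edges shared with $G_0$ is then at most $\Delta^2\le n^{2/3}$, and Markov's inequality completes the argument.

\emph{Relaxation time.} A given edge is deleted with probability at most $4/(\Delta n)$ in each step. Using its indicator as a test function shows that the spectral gap is $O(1/(\Delta n))$.

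For the converse, let $f\ge0$ have $\|f\|_2=1$ and be supported on at most half of $\OF$. For any positive function $v$ on $\OF$, reversibility gives $\EF(f)\ge\E[f^2(-\cL v)/v]$. Take $v=e^{\kappa_0\Phi}$. By~\eqref{eq:Rbig} and~\eqref{eq:lyap},
\[
1-\|\psi f\|_2^2\le\E[f^2R]\lesssim\EF(f)+o(1).
\]
The function $\psi f$ vanishes on at least half of $\OS$, so Lemmas~\ref{lem:switch} and~\ref{lem:compare} give
\[
\tfrac12\|\psi f\|_2^2\le\E\bigl(\psi f-\|\psi f\|_2\bigr)^2\lesssim\EF(f)+o(1).
\]
Together these imply $\EF(f)\ge\kappa$. Given any function on $\OF$, subtract its median and apply this bound to the positive and negative parts. We conclude that $-\cL$ has spectral gap at least $\kappa$ on $\OF$. By Lemma~\ref{lem:psd}, $P$ has no negative eigenvalues, so its relaxation time is $O(\Delta n)$.
\end{proof}

Two gaps separate Theorem~\ref{thm:main} from the conjecture of~\cite{CDGH} for fixed degree. One is the extra factor of $\log n$, which arises both in Lemma~\ref{lem:average} and in Lemma~\ref{lem:energy}. The other is the range $3\le\Delta<\Delta_0$, where the error terms of Section~\ref{sec:expander} are no longer small. We have not tried to estimate $\Delta_0$. The restriction $n\ge\Delta_0\Delta^3$ comes from the later stages of the proof, chiefly Lemma~\ref{lem:switch}, and we do not expect it to be necessary.

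\appendix
\section{Functional inequalities for switches}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
By scaling we may assume that $\|f\|_2=1$. Give each vertex $\Delta$ \emph{slots}. Let $M$ be a uniformly random perfect matching of the slots, conditioned to produce a simple graph. This graph has law $\pi$, and we regard $f$ as a function of $M$.

Reveal the $m=\Delta n/2$ pairs of $M$ in a uniformly random order. Let $Y_j$ be the conditional expectation of $f^2$ when $j$ pairs remain hidden. Then $Y_m=1$ and $Y_1=f^2$. For $\phi(z)=1/(1+z)$ we have
\[
\phi(z')-\phi(z)-\phi'(z)(z'-z)=\frac{(z'-z)^2}{(1+z)^2(1+z')}.
\]
This is at most $(\sqrt{z'}-\sqrt z)^2$, and when $z=1$ it is at least $(\sqrt{z'}-1)^2/4$. Telescoping $\E\phi(Y_j)$ along the martingale gives a chain rule for Hellinger distance (compare~\cite{Jay}):
\begin{equation}\label{eq:chain}
\E(f-1)^2\le4\sum_{j=2}^m\E\bigl(\sqrt{Y_{j-1}}-\sqrt{Y_j}\bigr)^2.
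\end{equation}
We estimate the terms one at a time.

\medskip\noindent\emph{Switching the hidden pairs.}
Fix $j\ge2$ and condition on the set $\Lambda$ of revealed pairs. Call the other $2j$ slots \emph{free}, and put $J=2j-1$. For a pair $e$ of free slots let
\[
P_e=\Prob_\Lambda(e\in M),\qquad a=\E_\Lambda f^2,\qquad a_e=\E_\Lambda[f^2\mid e\in M],
\]
with $a_e=0$ if $P_e=0$. The conditional value of the $j$th expectation in~\eqref{eq:chain} is
\[
\mathcal H(\Lambda)=\frac1j\sum_eP_e\bigl(\sqrt{a_e}-\sqrt a\bigr)^2\le2a.
\]

Let $k_1$ be the largest number of free slots at one vertex. Let $k_2$ be the maximum, over vertices $v$ with a free slot, of the number of free slots at vertices joined to $v$ by $\Lambda$. Put
\[
b=k_2+2(k_1^2-1),\qquad\delta=b/j.
\]
Two free slots which are not paired in $M$ \emph{conflict} if their vertices are equal or adjacent in the graph of $M$. Every free slot conflicts with at most $b$ others.

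Write $M(x)$ for the partner of a slot $x$. A pair $e=xy$ of free slots is \emph{allowed} in $M$ if $e\in M$, or if neither $x,y$ nor $M(x),M(y)$ conflict. In that case, let $T_eM$ be obtained by pairing $x$ with $y$ and, if $e\notin M$, pairing $M(x)$ with $M(y)$. This either leaves $M$ unchanged or performs a switch on its graph.

Call the matchings $T_{xz}M$, for allowed $xz$, the \emph{$x$-neighbours} of $M$. This relation is symmetric, and every $M$ has between $J-2b$ and $J$ $x$-neighbours. Let $\mathcal B_e$ be the event that $e$ is not allowed, and put
\[
\beta_e=\E_\Lambda[f^2;\,\mathcal B_e],\qquad\epsilon_e^2=\E_\Lambda\bigl[(f(T_eM)-f(M))^2;\,\mathcal B_e^{\,c}\bigr].
\]
We claim that
\begin{equation}\label{eq:step}
\mathcal H(\Lambda)\lesssim j^{-2}\sum_e\epsilon_e^2+\min(\delta,1)^2\,a.
\end{equation}
This is trivial unless $a>0$ and $\delta\le\delta_0$, where $\delta_0$ is a small absolute constant. So we assume both.

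The preimages under $T_e$ of a matching containing $e=xy$ are exactly its $x$-neighbours. Hence
\[
\E_\Lambda\bigl[f(T_eM)^2;\,\mathcal B_e^{\,c}\bigr]=(1-O(\delta))\,JP_ea_e.
\]
By the triangle inequality, the square root of the left side is within $\epsilon_e$ of $\sqrt{a-\beta_e}$. Therefore
\begin{equation}\label{eq:onepair}
JP_ea_e\lesssim a+\epsilon_e^2,\qquad\bigl|\sqrt{JP_ea_e}-\sqrt a\,\bigr|\lesssim\epsilon_e+\delta\sqrt a+\beta_e/\sqrt a.
\end{equation}

\medskip\noindent\emph{Pairs which are not allowed.}
We next show that, for pairs with $P_e>0$,
\begin{equation}\label{eq:beta}
\beta_e\lesssim\delta a+\eta_e,\qquad\text{where }\eta_e\ge0\text{ and }\sum_e\eta_e\lesssim\sum_e\epsilon_e^2.
\end{equation}
If $b=0$ then $\mathcal B_e$ is empty, so assume $b\ge1$. As $P_e>0$, the vertices of $x$ and $y$ are distinct and are not joined by $\Lambda$.

Let $\mathcal B'$ be the event that $M$ contains another free pair $e'$ between these two vertices. There are at most $k_1^2-1\le b$ candidates for $e'$, so~\eqref{eq:onepair} gives
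\[
\E_\Lambda[f^2;\,\mathcal B']\lesssim\delta a+J^{-1}\sum_{e'}\epsilon_{e'}^2.
\]

On $\mathcal B''=\mathcal B_e\setminus\mathcal B'$, the slots $x,y$ do not conflict but $M(x),M(y)$ do. Any matching $M'$ has at most $b+1$ $x$-neighbours in $\mathcal B''$. To see this, note first that it has none if $e\in M'$. Otherwise, suppose that $M=T_{xz}M'\in\mathcal B''$ with $z\ne M'(y)$. Then $M(y)=M'(y)$, and this slot conflicts with $z=M(x)$ in $M$. The only new neighbour acquired by the vertex of $z$ is the vertex of $x$. The slot $M(y)$ is not at that vertex, since $x,y$ do not conflict in $M$. So $z$ already conflicts with $M'(y)$ in $M'$, which leaves at most $b$ choices for $z$.

Sum the inequality $f(M)^2\le2f(M')^2+2(f(M)-f(M'))^2$ over all $M\in\mathcal B''$ and all their $x$-neighbours $M'$. This gives
\[
(J-2b)\,\E_\Lambda[f^2;\,\mathcal B'']\le2(b+1)a+2\sum_z\epsilon_{xz}^2.
\]
So~\eqref{eq:beta} holds with $\eta_e=J^{-1}\bigl(\sum_{e'}\epsilon_{e'}^2+\sum_z\epsilon_{xz}^2\bigr)$.

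Since $\beta_e\le a$, it follows that $\beta_e^2/a\lesssim\delta^2a+\eta_e$. Applying~\eqref{eq:onepair} and~\eqref{eq:beta} to the constant function $1$ shows that
\begin{equation}\label{eq:Pe}
JP_e=1+O(\delta)\qquad\text{whenever }P_e>0.
\end{equation}
Combining these estimates, $JP_e(\sqrt{a_e}-\sqrt a)^2\lesssim\epsilon_e^2+\eta_e+\delta^2a$. There are $jJ$ pairs $e$, and summing over them proves~\eqref{eq:step}.

\medskip\noindent\emph{Averaging over $\Lambda$.}
Given $M$, the hidden pairs form a uniformly random $j$-subset of the edges. Two given edges are both hidden with probability at most $j^2/m^2$. So the first term in~\eqref{eq:step} has mean $O(\ES(f)/m)$.

The second term has mean $\E[f(M)^2\min(\delta,1)^2]$, which we bound conditionally on $M$. By Chernoff bounds for the hypergeometric distribution, with probability at least $1-n^{-10}$ we have $k_1\lesssim j/n+\log n$ and $k_2\lesssim\Delta j/n+\log n$. As $j\le\Delta n$, this gives
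\begin{equation}\label{eq:typical}
\delta\lesssim\frac\Delta n+\frac{\log^2n}j.
\end{equation}
Moreover, $\delta=0$ unless two hidden edges share a vertex or are joined by an edge. This event has probability $O(j^2\Delta/n)$. Therefore
\begin{align*}
\sum_{j=2}^m\E\bigl[\min(\delta,1)^2\mid M\bigr]&\lesssim\frac{m\Delta^2}{n^2}+\sum_{j\ge2}\min\Bigl(1,\frac{j^2\Delta}n\Bigr)\frac{\log^4n}{j^2}+n^{-8}\\
&\lesssim\frac{\Delta^3}n+\sqrt{\frac\Delta n}\,\log^4n=o(1).
\end{align*}
Thus $\sum_j\E\,\mathcal H(\Lambda)\lesssim\ES(f)+o(1)$, and~\eqref{eq:chain} gives the first inequality of the lemma.

\medskip\noindent\emph{Entropy.}
By the chain rule, $\Ent(f^2)$ is the sum over $j$ of the mean of
\[
\mathcal K(\Lambda)=\frac1j\sum_eP_e\bigl(a_e\log(a_e/a)-a_e+a\bigr).
\]
We have $a_e/a\le1/P_e$, and $t\log t-t+1\lesssim(1+\log_+t)(\sqrt t-1)^2$ for $t\ge0$. If $\delta\le\delta_0$, then~\eqref{eq:Pe} gives $\mathcal K(\Lambda)\lesssim\mathcal H(\Lambda)\log n$.

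In all cases $\mathcal K(\Lambda)\le a\,j\log(2j)$, since $\Lambda$ has at most $(2j)^j$ completions. Given $M$, the event $\delta>\delta_0$ has probability at most $n^{-10}$ if $j\ge C\log^2n$, by~\eqref{eq:typical}. For smaller $j$ it has probability $O(j^2\Delta/n)$. So the sets $\Lambda$ with $\delta>\delta_0$ contribute $o(1)$ in total, and the second inequality follows.
\end{proof}

\end{document}
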